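\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}

\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\Z}{{\mathbf Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\dimtot}{dim\,tot}

\begin{document}

\title{The coefficients of the fibers\\
in the characteristic cycle\\
of a sheaf on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the coefficient of every cotangent fiber in the
characteristic cycle of an \'etale sheaf on a smooth surface, in terms
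of slopes and characteristic forms along finitely many divisors. No
assumption is made on the rank or on the ramification. As a
consequence, the Euler number is an explicit quadratic expression in
the logarithmic slopes on a suitable compactification.
\end{abstract}

Let $X$ be a smooth surface over an algebraically closed field of
characteristic $p>0$ and let $\F$ be a locally constant constructible
sheaf on a dense open subscheme $j\colon U\to X$. In \cite{S14}, Saito
attaches to $j_!\F$ a cycle
$$
\Char j_!\F=\rank\F\cdot[T^*_XX]
+(\text{lines over the boundary})
+\sum_x m_x\,[T^*_xX]
$$
of the cotangent bundle. He proves a Milnor formula for vanishing
cycles and an index formula for the Euler number. The lines and their
multiplicities are given by the ramification theory of Abbes and
Saito. The integers $m_x$ are defined by the cohomology of hyperplane
sections, and they are identified with invariants of ramification only
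where the ramification is non-degenerate
\cite[Proposition 3.19]{S14}. Thus, unlike the
Grothendieck--Ogg--Shafarevich formula, the index formula does not yet
express the Euler number in terms of ramification.

The two formulas have since been proved in every dimension \cite{Be},
\cite{S17}. They have been extended to proper direct images \cite{Ab}
and related to microlocalization and to non-acyclicity classes
\cite{SXY}, \cite{BXY}. In these works the cycle is still
characterized cohomologically, and its description by ramification
theory \cite[Theorem 7.14]{S17} still requires non-degeneracy. The
closest explicit results concern sheaves of rank one on surfaces. For
these, Kato \cite{K94} computed the Euler number by making the
ramification clean by blow-ups, and Yatagawa \cite{Ya} computed the
characteristic cycle. In higher rank, the Euler number is computed by
Deligne and Laumon \cite{La} when there is no fierce ramification, by
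Saito \cite{S09} when the sheaf is clean and has a single slope along
each divisor, and by Kato and Saito \cite{KS} from the fixed points of
a Galois covering after an alteration.

In this article we compute $m_x$ for every sheaf and every point.
Suppose that the boundary $D=\bigcup D_i$ has simple normal crossings.
Along $D_i$, the sheaf has logarithmic slopes $s_{i,a}$,
non-logarithmic slopes $r_{i,a}$ and characteristic forms
$\eta_{i,a}$, for $1\leqq a\leqq\rank\F$. At a point where $\F$ is
clean, we prove in Theorem \ref{thmcl} that
$$
m_x=\sum_{D_i\ni x}\sum_a s_{i,a}\ord_x\eta_{i,a}
+\sum_a\bigl(r_{1,a}r_{2,a}+s_{1,a}s_{2,a}\bigr),
$$
the last sum being present only if two components $D_1,D_2$ cross at
$x$. Both filtrations occur, and a clean point may well be degenerate.
At an arbitrary point, Theorem \ref{thmmain} gives $m_x$ as a finite
sum of such terms and of intersection numbers on a blow-up. We deduce
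in Theorem \ref{thmEu} that every $(U,\F)$ has a compactification on
which
$$
\chi_c(U,\F)=\rank\F\cdot\chi_c(U)
+\sum_{i,a}s_{i,a}\,(K_X+D+s_{i,a}D_i,\,D_i)
+2\sum_{x\ \text{crossing}}\sum_a s_{1,a}s_{2,a}.
$$

The formula at a clean point is proved as follows. A translation in a
suitable direction determines the slope of the nearby cycles at each
point of the Milnor fiber. This gives the multiplicity of every slope
of the vanishing cycles, and the sum of the slopes is then evaluated
by an integration of Jensen type.

To reach an arbitrary point, we need Kato's blow-up procedure to stop
in every rank. This is Theorem \ref{thmres}; the existence of a clean
model was expected by Abbes and Saito \cite{AS11}. For connections in
characteristic $0$, the analogous theorem is due to Kedlaya
\cite{Ke10} and Mochizuki \cite{Mo}, and it is applied to Euler numbers
by Hu and Teyssier \cite{HT}. From Kedlaya's work \cite{Ke10},
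\cite{Ke11} we take the use of radii of convergence, of their
convexity, and of the valuative tree \cite{FJ}. We also use Temkin's
theorem that coverings of discs are radial \cite{Te}. The additional
tool is that translations along the fibers of a coordinate function
are isometries for all the later blow-ups.

The results are limited to surfaces. We do not treat the expectation
of Abbes and Saito in higher dimension, we do not bound the number of
blow-ups, and we do not claim that a clean model stays clean after
further blow-ups.

Section 1 recalls ramification theory in terms of polydiscs and gives
a criterion for cleanliness. Section 2 proves that the blow-ups stop.
Section 3 computes the vanishing cycles, the characteristic cycle and
the Euler number.

\tableofcontents

\section{Ramification theory and polydiscs}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let
$\Lambda$ be a finite field of characteristic $\ell\neq p$. We may and
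do assume that it contains a primitive $p$-th root of unity, and we
write $\cL(h)$ for the Artin--Schreier sheaf of a function $h$. A
\emph{sheaf} means a locally constant constructible sheaf of
$\Lambda$-modules. Unless otherwise stated, $X$ is a smooth surface
over $k$, $D$ is a divisor with simple normal crossings and $\F$ is a
sheaf on $U=X\setminus D$.

\subsection{Slopes and thresholds}

A \emph{test point at} $x\in D$ is a $k$-morphism
$Q\colon{\rm Spec}\,\cO_C\to X$ sending the generic point into $U$ and
the closed point to $x$. Here $C$ is an algebraically closed field,
complete for a real valuation $v$, which we enlarge freely. We often
identify $Q$ with the semi-valuation $h\mapsto v(h(Q))$.

Take local coordinates $(t_1,t_2)=(t,u)$ such that $D$ is defined by
$t_1$ or by $t_1t_2$. Put $T_i=t_i/t_i(Q)-1$ if $t_i$ defines a branch
of $D$, and $T_i=t_i-t_i(Q)$ otherwise. For $\rho>0$, let
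$B_X(Q,\rho)\subset U_C^{\rm an}$ be the closed polydisc around $Q$
defined by $v(T_1),v(T_2)\geqq\rho$. It does not depend on the
coordinates. The union $B_X(Q)$ of these is an open unit polydisc.

The \emph{threshold} of a sheaf on an open unit polydisc ${\mathbf B}$
is the infimum of the $\rho>0$ such that it is constant on
${\mathbf B}(\rho)=\{v(T_i)\geqq\rho\}$. A section of an \'etale
covering over a closed polydisc extends to a neighborhood. Hence the
sheaf is constant on ${\mathbf B}(\rho)$ if and only if $\rho$ is
strictly larger than the threshold. Let $\rho_X(Q)$ denote the
threshold of $\F$ on $B_X(Q)$, and $\rho^i_X(Q)$ its threshold on the
$T_i$-axis.

Let $\xi$ be the generic point of a component $\{t=0\}$ of $D$.
Decompose the stalk of $\F$ into irreducible representations of the
wild inertia group at $\xi$. A non-trivial one has a logarithmic slope
$s>0$ and a non-logarithmic slope $r>1$, with $s\leqq r\leqq s+1$
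\cite{AS02}. It has a refined Swan conductor $\omega$ and a
characteristic form $\eta$, where $t^s\omega$ and $t^r\eta$ are
non-zero elements of $\Omega^1_X(\log D)\otimes\overline{k(\xi)}$ and
of $\Omega^1_X\otimes\overline{k(\xi)}$ \cite{S09}, \cite{nonlog}. For
the trivial representation we put $s=0$, $r=1$ and
$\omega=\eta=dt/t$. Repeating each constituent according to its
dimension, we get a list
$$(s_a,r_a,\omega_a,\eta_a),\qquad 1\leqq a\leqq\rank\F.$$
For a closed point $x$ of the component, let $\ord_x\eta_a$ be the
mean of the orders of $t^{r_a}\eta_a$ at the points above $x$ of a
finite normal covering of the component on which it is defined. Here
$t$ is an equation at $x$, and a uniformizer of the component has
order $1$. We define $\ord_x\omega_a$ in the same way, from
$t^{s_a}\omega_a$ and $\Omega^1_X(\log D)$. The sums over $a$ that
occur below are additive in $\F$ and \'etale local.

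We use the following two results.

\begin{itemize}
\item[(A)] \cite[Sections 1.3, 1.4]{S09}, \cite{AS11}. Let $s>0$ be a
rational number with $s\geqq s_a$ for all $a$. Let $S$ be a trait,
finite over the henselization at $\xi$, such that $t^s\in\cO_S$ and
$\F$ is constant on its generic point. Consider the affine plane over
$S$ with coordinates $T_1/t^s,T_2/t^s$, henselized along its closed
fiber. The pull-back of $\F$ extends to a sheaf on it. The restriction
to the geometric closed fiber is $\bigoplus_a\cL(t^s\omega_a)$, where
$t^s\omega_a$ is regarded as a linear form and is $0$ if $s_a<s$. The
same holds for $r>1$, the $r_a$, the $\eta_a$ and the coordinates
$(t_i-t_i(Q))/t^r$ \cite{nonlog}, and also on curves.
\item[(B)] \cite{Xi}. Swan conductors are integers. Hence, if $N$ is
the degree of a Galois covering trivializing $\F$, all logarithmic
slopes of $\F$ and of its pull-backs lie in $\frac1N\Z$.
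\end{itemize}

By (A), we have $\rho_X(Q)=\max_as_a\cdot v(t)$ for a test point $Q$ at
$\xi$.

\begin{lm}\label{lmrel}
{\rm 1.} If $r_a>s_a$, then $\eta_a$ is a multiple of $dt$.

{\rm 2.} If $r_a<s_a+1$, then the residue of $\omega_a$ is $0$. If no
residue is $0$, then the $\eta_a$ are, up to order, the forms
${\rm res}(\omega_a)\,dt/t$.
\end{lm}

\begin{proof}
We may assume that the local Galois representation at $\xi$ is
irreducible and wild, so that $s_a=s$ and $r_a=r$. Take $Q$ at $\xi$
with $v(t)=1$. The disc $v(u-u(Q))\geqq r$ of the $u$-axis lies in
$B_X(Q,r)$, on which $\F$ is constant if $r>s$. This proves 1. The
disc $v(t-t(Q))\geqq s+1$ of the $t$-axis is the $T_1$-axis of
$B_X(Q,s)$. Comparing the two descriptions (A) on it gives 2.
\end{proof}

The next lemma is an analogue of Hartogs' theorem on radii of
convergence. We assume that $X$ is affine.

\begin{lm}\label{lmT}
Let $S$ be a reduced affinoid space over $C$. Let
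$S\times{\mathbf B}\to U^{\rm an}_C$ be a morphism under which the
functions on $X$ are bounded by $1$.

{\rm 1.} The threshold of $\F$ on $\{Q\}\times{\mathbf B}$ is the
supremum of a family of functions $Q\mapsto-v(h(Q))/n$, with
$h\in\cO(S)$ and $n\geqq1$. The same holds for $\rho_X$ and
$\rho^i_X$, with $h\in\cO(U)$.

{\rm 2.} If $\F$ is constant on $\{Q\}\times{\mathbf B}(\rho)$ for
every point $Q$ of $S$, then every section of $\F$ on $S\times\{0\}$
extends to $S\times{\mathbf B}(\rho)$.
\end{lm}

\begin{proof}
Let $V\to U$ be the finite \'etale scheme representing $\F$, and
$\overline V$ the normalization of $X$ in $V$. A function $g$ on
$\overline V$ has a Taylor expansion $\sum g_\alpha T^\alpha$ with
coefficients in $\cO(V\times_US)$, or in $\cO(V)$ in the case of
$\rho_X$ and $\rho_X^i$. If a point $Q'$ of $V$ above $Q$ extends to a
section on ${\mathbf B}(\rho)$, then $g$ is bounded by $1$ on this
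section, so $v(g_\alpha(Q'))+|\alpha|\rho\geqq0$. Conversely, if these
inequalities hold for all $g$ and $\alpha$, the series define a
section on every smaller polydisc. The threshold is therefore the
supremum of $0$ and of the $-v(g_\alpha(Q'))/|\alpha|$. The minimum of
$v(g_\alpha(Q'))$ over $Q'$ is $\min_nv(h_n(Q))/n$, where the $h_n$
are the coefficients of the characteristic polynomial of $g_\alpha$.
This proves 1. In 2, the series converge at the finitely many Shilov
points of $S$, and hence uniformly on $S$.
\end{proof}

\subsection{Clean points}

Let $x\in D$ be a closed point, $X_x$ the henselization and $U_x$ the
inverse image of $U$. Let $\F$ be a sheaf on $U_x$. Let $Y$ be the
normalization of $X_x$ in a finite normal extension of its function
field, over which $\F$ becomes constant with fiber $M$. Let
$\pi\in\cO_Y$ be a non-unit that is a product of rational powers of
equations of the branches of $D$. Let $\cP$ be the henselization of
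$\A^d_Y$ along $\pi=0$.

A \emph{family of polydiscs} is a morphism $\varphi\colon\cP\to X_x$
such that the functions $\varphi^*t_i/t_i-1$ (or $\varphi^*t_i-t_i$,
if $t_i$ defines no branch) are divisible by $\pi$ and vanish on the
zero section. A lift $Q'$ to $Y$ of a test point $Q$ at $x$ then gives
a map from the closed unit polydisc to $B_X(Q,v(\pi))$. Let
$H(Q')\subset{\rm Aut}(M)$ be the monodromy group of $\F$ on this
polydisc. The first assertion below is close to the purity theorem of
\cite{AS11}.

\begin{pr}\label{prfam}
Assume that $\F$ is constant on the open unit polydisc for every $Q'$.
Let $Y'\to Y$ be a resolution of singularities, with closed fiber
$Y'_0$.

{\rm 1.} The pull-back of $\F$ extends to a sheaf on $\cP\times_YY'$.
Its restriction to $\A^d\times Y'_0$ is the pull-back of a sheaf $\E$
on $\A^d_k$.

{\rm 2.} The group $H=H(Q')$ is the monodromy group of $\E$. It is a
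$p$-group and is independent of $Q'$. If the automorphisms of $Y$ over
$X_x$ preserve $\varphi$ up to a linear change of coordinates, then
$M^H$ is the fiber of a direct summand of $\F$.
\end{pr}

\begin{proof}
1. Expand a function on $\overline V$ along the section given by an
element of $M$, as in Lemma \ref{lmT}. The coefficients are functions
on $Y\times_XU$ with non-negative valuation at every $Q'$. Since $Y$
is normal, they lie in $\cO_Y$. So the covering $\varphi^*V$ splits on
the completion along the zero section. Every boundary divisor of the
regular scheme $\cP\times_YY'$ meets the zero section. Hence
$\varphi^*V$ is unramified along these divisors, and it extends by the
Zariski--Nagata purity theorem. The scheme $Y'_0$ is proper and
connected, so
$\pi_1(\A^d\times Y'_0)=\pi_1(\A^d)\times\pi_1(Y'_0)$
\cite[X, 1.7]{SGA1}. The second factor acts trivially, because the
sheaf is constant on the zero section.

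2. The point $Q'$ lifts to $Y'$. So the covering of the polydisc has
\'etale reduction, given by $\E$, and the two monodromy groups agree.
Take for $Q$ the monomial valuation with $v(t)=1$ and with $v(u)>0$
rational and small. It is centered at the generic point of a divisor
on a toric blow-up $X'$, and $B_X(Q,v(\pi))\subset B_{X'}(Q)$. Tame
coverings split on $B_{X'}(Q)$, so $H$ is a $p$-group. Under the last
assumption, we have $H(\sigma Q')=\sigma H(Q')\sigma^{-1}$ for every
automorphism $\sigma$. Thus $H$ is normal in the monodromy group of
$\F$, and averaging over $H$ is an idempotent endomorphism of $\F$.
\end{proof}

Let $s_i$ be the largest logarithmic slope of $\F$ along the branch
$D_i=\{t_i=0\}$. Put $R=\sum s_iD_i$, $\pi=\prod t_i^{s_i}$ and
$R(Q)=v(\pi(Q))$.

\begin{df}\label{dfcl}
An indecomposable sheaf on $U_x$ is {\em clean} if, along each branch
with $s_i>0$, all its logarithmic slopes equal $s_i$ and all the forms
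$\pi\omega_a$ are regular and non-zero at $x$. A sheaf on $U$ is
{\em clean at $x$} if its indecomposable summands on $U_x$ are clean.
\end{df}

This is the notion of \cite{K94}, \cite{AS11}. The definition in
\cite{AS11} also asks that the ramification be bounded by $R+$; the
next proof shows that this holds automatically. A sheaf is clean at
all but finitely many closed points of $D$, since its slope
decomposition is defined on an \'etale neighborhood of each generic
point.

\begin{pr}\label{prcl}
Let $\F$ be an indecomposable sheaf on $U_x$.

{\rm 1.} Along a branch with $s_i>0$, the forms $\pi\omega_a$ are
regular at $x$.

{\rm 2.} If $\F$ is clean, then $\rho_X(Q)=R(Q)$ for every test point
$Q$ at $x$. If $\F$ is not clean, then $\rho_X(Q)<R(Q)$ for every such
$Q$.
\end{pr}

\begin{proof}
Write $\rho_X=\sup(-v(h)/n)$ by Lemma \ref{lmT}. Evaluation at the
generic points of the branches gives ${\rm div}\,h+nR\geqq0$. Hence
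$\rho_X(Q)\leqq R(Q)$. This settles the case $R=0$.

If $R\neq0$, we apply Proposition \ref{prfam} to the polydiscs
$B_X(Q,R(Q))$. Let $\widetilde D\to Y'$ be a sufficiently large trait
finite over a branch with $s_i>0$. By (A), the extended sheaf on
$\A^2_{\widetilde D}$ has generic fiber $\bigoplus_a\cL(\pi\omega_a)$.
If some $\pi\omega_a$ had a pole, this sheaf would be ramified along
the closed fiber. This proves 1 and shows that
\begin{equation}
\E=\textstyle\bigoplus_a\cL\bigl((\pi\omega_a)(x)\bigr).
\label{eqE}
\end{equation}
Since $\F$ is indecomposable, $M^H$ is $0$ or $M$. In the first case,
$\F$ is clean and is not constant on $B_X(Q,R(Q))$. In the second, it
is not clean and is constant on $B_X(Q,R(Q))$.
\end{proof}

\section{Termination of blow-ups}

On a blow-up of $X$ at points of $D$, the boundary is the reduced
inverse image of $D$.

\begin{thm}\label{thmres}
Blow up the points where $\F$ is not clean, and repeat. After finitely
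many steps, $\F$ is clean at every point.
\end{thm}

Suppose that the process does not stop. By K\"onig's lemma, there is
an infinite sequence of non-clean points $x_0,x_1,\ldots$, each lying
on the blow-up of the preceding one. The images of the local
fundamental groups in the monodromy group of $\F$ decrease, so they
stabilize. Drop finitely many terms and pass to an \'etale
neighborhood. Then $\F$ is a direct sum of sheaves $\F_i$, each
indecomposable at every $x_n$. We will find an $n$ such that all the
$\F_i$ are clean at $x_n$. Until Section \ref{sslin}, we write $\F$
for one of these summands.

\subsection{Sequences of crossing points}

\begin{pr}\label{prcross}
If every $x_n$ is a crossing point of the boundary, then $\F$ is clean
at $x_n$ for all large $n$.
\end{pr}

\begin{proof}
The polydiscs, and hence their threshold $\rho$, are the same for all
the models. The divisor $R_{n+1}$ is the pull-back of $R_n$ minus
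$e_n$ times the exceptional curve. If $\F$ is clean at $x_n$, then
$e_n=0$ and $\F$ is clean at $x_{n+1}$, by Proposition \ref{prcl}.
Suppose that $\F$ is never clean. Then $e_n\geqq1/N$ for all $n$, by
the same proposition and (B).

Assume first that a branch $E$ passes through all $x_n$ for $n$ large.
If the largest slope along $E$ is $0$, the largest slope along the
other branch drops by $e_n$ at each step, which is impossible.
Otherwise, the order at $x_n$ of a non-zero form $\pi_n\omega_a$ on
$E$ drops by $e_n$ at each step. This contradicts Proposition
\ref{prcl}.1.

In the remaining case, let $s(\theta)$ be the value of $\rho$ at the
monomial valuation $v(t_1)=1$, $v(t_2)=\theta$. It is convex by Lemma
\ref{lmT}, and $s(a/q)\in\frac1{Nq}\Z$. The $x_n$ correspond to nested
Farey intervals shrinking to an irrational number $\theta_\infty$. The
chord of $s$ over a Farey interval has slope in $\frac1N\Z$. The
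slopes of the chords between consecutive left endpoints are monotone
and bounded, so they are eventually constant, and likewise on the
right. Thus $s$ is affine with rational coefficients on each side of
$\theta_\infty$. The two affine functions agree at $\theta_\infty$, so
they are equal. Hence $e_n=0$ for large $n$, a contradiction.
\end{proof}

\subsection{Translations along the fibers}

Assume from now on that infinitely many points of the sequence are
smooth points of the boundary. We keep only these in the numbering. So
$x_n$ lies on a single boundary component $E_n=\{t_n=0\}$ of a model
$X_n$. Let $u_n$ be a general second coordinate at $x_n$. We normalize
all valuations by $v(t_0)=1$. Let $w_n$ be the valuation of $E_n$ and
write $w_n(t_n)=1/m_n$. Let $W_n$ be the space of semi-valuations
centered at $x_n$. For $\theta\geqq0$, let $w_{n,\theta}$ be the
monomial valuation with values $1/m_n$ at $t_n$ and $\theta$ at $u_n$.
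We write $B_n$, $\rho_n$, $\rho^i_n$ for $B_{X_n}$, $\rho_{X_n}$,
$\rho^i_{X_n}$, and put $s_n=\rho_n(w_n)$.

Only crossing points lie between $x_n$ and $x_{n+1}$. Hence
$$
w_{n+1}=w_{n,\theta_n},\qquad
\theta_n=\frac{k_n}{q_nm_n},\qquad m_{n+1}=q_nm_n
$$
for coprime integers $0<k_n\leqq q_n$. The point $x_{n+1}$ lies in the
open orbit of this toric divisor. So, for
$Q\in W_{n+1}\cup\{w_{n+1}\}$, we have
\begin{equation}
B_{n+1}(Q,\rho)=\{v(T_1)\geqq\rho,\ v(T_2)\geqq\rho+\theta_n\}
\subset B_n(Q,\rho)
\label{eqB}
\end{equation}
in the coordinates of $B_n(Q)$. In particular the sequence $s_n$ is
non-increasing. The $w_n$ increase to a semi-valuation lying in every
$W_n$. We fix a test point $P$ inducing it.

Call a real function $\lambda$ on $W_n\cup\{w_n\}$ \emph{admissible}
if it is a supremum of functions ${\rm const}-v(h)/l$, with
$h\in\cO_{X_n,x_n}[1/t_n]$ and $l\geqq1$. Then
$\theta\mapsto\lambda(w_{n,\theta})$ is convex, non-increasing and
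lower semi-continuous, hence continuous. Let
$\deg_n\lambda\in[0,\infty]$ be minus its right derivative at $0$.

\begin{lm}\label{lmdeg}
{\rm 1.} For an admissible function $\lambda$, we have
$$
\deg_{n+1}\lambda\leqq
\frac{\lambda(w_n)-\lambda(w_{n+1})}{q_n\theta_n}
\leqq\frac{\deg_n\lambda}{q_n}.
$$

{\rm 2.} We have $\deg_n\rho_n\in\frac1N\Z\cup\{\infty\}$. It is $0$
if and only if $\F$ is clean at $x_n$.
\end{lm}

\begin{proof}
1. Let $d$ be the left derivative at $\theta_n$ of the concave
function $w_{n,\theta}(h)$. The initial form of $h$ at $w_{n+1}$ is a
monomial times a polynomial in $u_n^{q_n}/t_n^{k_n}$ of degree at most
$d/q_n$. Its order at $x_{n+1}$ is therefore at most
$d/q_n\leqq(w_{n+1}(h)-w_n(h))/(q_n\theta_n)$. With
$\varepsilon=\theta/(q_n\theta_n)$, this gives
$$
w_{n+1,\theta}(h)\leqq(1+\varepsilon)\,w_{n+1}(h)-\varepsilon\,w_n(h).
$$
Taking suprema, we obtain
$\lambda(w_{n+1,\theta})\geqq
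(1+\varepsilon)\lambda(w_{n+1})-\varepsilon\lambda(w_n)$.
This is the first inequality. The second follows from convexity.

2. The last assertion follows from Proposition \ref{prcl} and
convexity. For the first, rescale so that $m_n=1$, and assume
$s_n>0$. The Gauss point of a closed disc of the $T_1$-axis through
$w_{n,\theta}$ induces $w_{n,\theta}$ again. So, by Lemma
\ref{lmT}.2, $\F$ is constant on a product of two closed discs around
$w_{n,\theta}$ as soon as it is constant on both axes. At
$w_{n,\theta}$, it follows that $\rho_n=\max(\rho^1_n,\rho^2_n)$. For
$\theta$ rational, it also follows that the largest logarithmic slope,
measured by $w_{n,\theta}$, is $\sigma=\max(\rho^1_n,\rho^2_n-\theta)$.
After adjoining $t_n^{1/p}$, it becomes
$\sigma'=\max(\rho^1_n/p,\rho^2_n-\theta)$. For small $\theta$, the
number $\rho_n$ is close to $s_n$, so it equals $\sigma$ or
$\sigma'+\theta$. Take $\theta=1/q$ with $q$ a large multiple of $p$.
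By (B), we get $q\,(s_n-\rho_n(w_{n,1/q}))\in\frac1N\Z$. Now let $q$
tend to infinity.
\end{proof}

Put $g=t_0$ and $y=u_0$. For $v(e)>0$, let $\tau_e$ be the translation
$(g,y)\mapsto(g,y+e)$.

\begin{lm}\label{lmhom}
There is a non-decreasing sequence $\delta_n\geqq0$ with the following
properties, for every $Q\in W_n$.

{\rm 1.} The points $\tau_eQ$ with $v(e)>\delta_n$ lie in $W_n$, and
they induce all the semi-valuations of $W_n$.

{\rm 2.} For $v(e)>\delta_n$, the map $\tau_e$ is an isometry of
$B_n(Q)$. In particular, $\tau_eB_n(Q,\rho)=B_n(\tau_eQ,\rho)$.

{\rm 3.} If $\rho>0$ and $v(e)\geqq\delta_n+\rho$, then
$\tau_eQ\in B_n(Q,\rho)$.
\end{lm}

\begin{proof}
The space $W_0$ is the open unit disc over $K_0=k((g))$, with
coordinate $y$. Take $\delta_0=0$. For $n\geqq1$, the subset $W_n$ is
open and connected, its boundary is $\{w_n\}$, and $v(y)=\theta_0$ on
it. Over the completed algebraic closure of $K_0$, the points above
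$w_n$ form a finite Galois orbit. They are thus the Gauss points of
discs $v(y-a)\geqq\delta_n$, with the same $\delta_n$. The inverse
image of $W_n$ is a union of connected components of the complement of
these points, and it omits the outer component. So it is a union of
discs $v(y-a)>\delta_n$. These discs are conjugate, since $W_n$ is
connected. This proves 1.

Since $g$ is $t_n^{m_n}$ times a unit, $B_n(Q)$ is the connected
component of $Q$ in the locus of points that lie over $W_n$ and
satisfy $v(g/g(Q)-1)>0$. The $\tau_e$ preserve this locus and form a
connected family, so they preserve $B_n(Q)$. By the Schwarz lemma, a
morphism of open unit polydiscs does not increase distances. Applying
this to $\tau_{\pm e}$ gives 2, and applying it to $e\mapsto\tau_eQ$
gives 3.
\end{proof}

\begin{lm}\label{lmbad}
If $\F$ is not clean at $x_n$, there exist $0<\rho<s_n$ and $e$ with
$v(e)>\delta_n$ such that $\F$ is constant on $B_n(P,\rho)$ but not on
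$\tau_eB_n(P,\rho)$.
\end{lm}

\begin{proof}
By Proposition \ref{prcl}, we can choose $\rho$ with
$\rho_n(P)<\rho<s_n$. We have $\rho_n(w_{n,\theta})>\rho$ for small
$\theta>0$. By Lemma \ref{lmhom}, it suffices to choose $e$ such that
$\tau_eP$ induces $w_{n,\theta}$.
\end{proof}

Put $A_n=\theta_0+\cdots+\theta_{n-1}$ and $A=\lim A_n$.

\begin{pr}\label{prinf}
If $A=\infty$, then $\F$ is clean at $x_n$ for all large $n$.
\end{pr}

\begin{proof}
Apply Lemma \ref{lmhom} also to the coordinates $(g(1+y),y)$, and call
the resulting sequence $\delta'_n$. Let $\partial$ and $\partial'$ be
the tangent vectors at $P$ of the two translations. By Lemma
\ref{lmhom}.3, their valuations in the coordinates of $B_n(P)$ are at
least $-\delta_n$ and $-\delta'_n$. The valuation of
$\partial\wedge\partial'$ is $0$ for $n=0$, so it is $-A_n$ in general
by (\ref{eqB}). Hence $\delta_n+\delta'_n\geqq A_n$, and we may assume
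$\delta_n\to\infty$.

Let $\delta_n>s_0$. Then $\F$ is constant on the disc
$\{\tau_eQ\mid v(e)\geqq\delta_n\}$ for every $Q\in W_0$. By Lemma
\ref{lmT}.2, if $\F$ is constant on $B_n(P,\rho)$, it is constant on
$\tau_eB_n(P,\rho)$. We conclude by Lemma \ref{lmbad}.
\end{proof}

For the rest of Section 2 we assume $A<\infty$. Then $q_n\geqq2$
infinitely often, and $m_n\to\infty$. A formal branch other than $E_0$
that passes through $x_n$ has degree at least $m_n$ over $K_0$. So
every formal branch passes through only finitely many $x_n$. It
follows that $P$ induces a valuation, and that a non-zero rational
function is a power of $t_n$ times a unit at $x_n$ for large $n$.

\begin{lm}\label{lmc}
There is an integer $n_1$ such that the threshold of $\F$ on the disc
$\{\tau_eQ\mid v(e)>0\}$ has the same value $c$ for all
$Q\in W_{n_1}$.
\end{lm}

\begin{proof}
We use two facts from \cite[Sections 2, 3]{Te}. First, a finite
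covering of curves over a complete algebraically closed field has a
skeleton, outside of which it consists of coverings of open discs by
open discs. Second, an \'etale Galois covering of an open disc by an
open disc is radial, so the radius of splitting is the same at all
points.

Apply this to the generic fiber over the $g$-line of a Galois covering
trivializing $\F$. The skeleton meets the disc $v(y)>0$ in a finite
tree. Choose a $\overline K_0$-point below each of its ends. An open
disc containing none of these points misses the skeleton, so the
threshold is constant on it. These points are formal branches, and
they do not lie in $W_n$ for large $n$. Finally, the discs above $W_n$
are conjugate, and the threshold depends only on the semi-valuation.
\end{proof}

\subsection{Slopes tending to zero}

\begin{pr}\label{przero}
Assume that $p$ divides infinitely many $q_n$ and that $s_n\to0$. Then
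$\F$ is clean at $x_n$ for all large $n$.
\end{pr}

\begin{proof}
If $c\leqq\delta_n$ for some $n$, we conclude as in the last paragraph
of the proof of Proposition \ref{prinf}. So assume $\delta_n<c$ for
all $n$. Suppose that $\F$ is not clean at $x_n$ for some large $n$,
and take $\rho$ and $e$ as in Lemma \ref{lmbad}. Lemma \ref{lmhom}.3
gives
\begin{equation}
c-\delta_n<\rho<s_n.
\label{eqcd}
\end{equation}
In particular $\delta_n\geqq c/2$. We will show that $\F$ is constant
on $\tau_eB_n(P,\rho)$.

Let $V\to U$ be a Galois covering of degree $N$ trivializing $\F$.
Extend it to a proper morphism $Y\to X_{n_1}$ from a smooth surface
whose boundary has simple normal crossings. Choose a lift $P'$ of $P$
and put ${\mathbf B}=B_Y(P')$. This polydisc does not depend on $n$,
and it maps into $B_{n_1}(P)$. Compose this map with $\tau_e$, and let
$H(e)$ be the threshold of the pull-back of $\F$ to ${\mathbf B}$. We
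have $H\leqq s_0$ by the Schwarz lemma, and $H(e)=0$ for $v(e)>c$ by
Lemmas \ref{lmT}.2 and \ref{lmc}. By Lemma \ref{lmT}.1, the maximum of
$H$ on $\{v(e)\geqq\beta\}$ is a convex function of $\beta\geqq c/2$.
With $C_1=2s_0/c$, we obtain from (\ref{eqcd})
\begin{equation}
H(e)\leqq C_1(c-\delta_n)<C_1\rho.
\label{eqH}
\end{equation}
We take $V$ minimal, so that $B_n(P,\rho)$ lifts to a polydisc
$B'\subset V^{\rm an}$ through $P'$. By (\ref{eqH}), it suffices to
show that $B'\subset{\mathbf B}(C_1\rho)$.

Consider a finite set of non-zero functions $z$ that generates the
ring of an affine neighborhood of the center of $P'$ and contains
equations of the boundary. Choose $n_2\geqq n_1$ such that each
non-zero coefficient $a_l$ of their characteristic polynomials is a
power of $t_{n_2}$ times a unit at $x_{n_2}$. Suppose that
$B_n(P,\rho)\subset B_{n_2}(P,\rho')$. Then
$v(a_l/a_l(P)-1)\geqq\rho'$ on $B_n(P,\rho)$. Let $z_1,\ldots,z_N$ be
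the roots of $\sum a_l(P)Z^l$. At each point of $B'$, the equation
$\sum a_lz^l=0$ gives
$$
\sum_l\bigl(v(z-z_l)-\min(v(z),v(z_l))\bigr)\geqq\rho'.
$$
So $v(z/z_l-1)\geqq\rho'/N$ for some $l$. Since $B'$ is connected, we
have $v(z/z(P')-1)\geqq\rho'/N$ on all of $B'$. Hence
$B'\subset{\mathbf B}(\rho'/N)$.

It remains to see that we may take $\rho'=NC_1\rho$. Suppose that $p$
divides $q_l$. Then $t_l$ is $t_{l+1}^{q_l}$ times a unit. By
(\ref{eqB}), the coordinates of $B_l(P)$ satisfy
$v(T_1)\geqq\min(p\sigma,\sigma+\theta_{l+1})$ and
$v(T_2)\geqq\sigma+\theta_l$ on $B_{l+2}(P,\sigma)$. So
$B_{l+2}(P,\sigma)\subset B_l(P,p\sigma)$ for small $\sigma$. Use this
for $\nu$ well separated indices $l\geqq n_2$, where
$p^\nu\geqq NC_1$. Since $\rho<s_n\to0$, we get
$B_n(P,\rho)\subset B_{n_2}(P,p^\nu\rho)$ for large $n$.
\end{proof}

\subsection{The remaining summands}\label{sslin}

For the other summands we only show that they are clean infinitely
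often. We must therefore treat them together. An index $i$ will denote
the invariants of $\F_i$, and we choose $n_1$ so that Lemma \ref{lmc}
holds for all of them.

\begin{pr}\label{prlin}
Let $(\F_i)_{i\in I}$ be a finite family of sheaves, indecomposable at
every $x_n$. Assume either that no $q_n$ is divisible by $p$, or that
$s_{i,n}>A$ for all $i$ and $n$. Then there are infinitely many $n$
such that all the $\F_i$ are clean at $x_n$.
\end{pr}

\begin{proof}
By Lemma \ref{lmhom}, the valuation $J_n$ of $dg/g$ in
$\Omega^1_{X_n}(\log E_n)$ is constant on $W_n$. So $dg/g$ is a power
of $t_n$ times $a\,dt_n/t_n+b\,du_n$, where $a$ and $b$ are regular at
$x_n$ and one of them is a unit. If $a$ is a unit, then $J_{n+1}=J_n$,
and we call the $T_1$-axis the \emph{good axis} of $X_n$. Otherwise,
$v(a)\geqq\theta_n$ on $W_{n+1}$, so $J_{n+1}=J_n+\theta_n$, and we
call the $T_2$-axis the good axis. Thus $J_n\leqq A$. If no $q_n$ is
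divisible by $p$, then $J_n=0$ for all $n$.

Let $H_{i,n}$ be the threshold of $\F_i$ on the good axis of $X_n$. We
consider the admissible functions
$$
\lambda_{i,n}=H_{i,n}+J_n-c_i,\qquad
\varphi_{i,n}=\rho_{i,n}+J_n-c_i.
$$
Let $n>n_1$ and $l\in\{n,n+1\}$. We claim that
\begin{equation}
\varphi_{i,l}=\max(\lambda_{i,n},\,2J_l-A_l)
\quad\text{at $w_{l,\theta}$, for small $\theta\geqq0$.}
\label{eqmax}
\end{equation}
Note that the second term does not depend on $i$.

Let $Q=w_{l,\theta}$ and $\rho>J_l$. On $B_l(Q)$, the function
$G=g/g(Q)-1$ is a power series with integral coefficients, whose
linear part has valuation $J_l$. On $B_l(Q,\rho)$, the higher terms
have valuation at least $2\rho>\rho+J_l$. So $G$ identifies
$B_l(Q,\rho)$ with the product of the disc $v(G)\geqq\rho+J_l$ and of
another closed disc. By (\ref{eqB}), we can take as zero section the
disc $v(T)\geqq\rho+J_l-J_n$ of the good axis of $X_n$. The form
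$dG\wedge dy$ has valuation $A_l$ on $B_l(Q)$. Hence the fibers are
orbits of $\{\tau_e\mid v(e)\geqq\rho+A_l-J_l\}$. By Lemmas
\ref{lmT}.2 and \ref{lmc}, the sheaf $\F_i$ is constant on
$B_l(Q,\rho)$ if and only if
$$\rho+J_l-J_n>H_{i,n}\quad\text{and}\quad\rho+A_l-J_l>c_i.$$
This equivalence holds for all $\rho>J_l$. It gives (\ref{eqmax}) if
$J_n=J_l=0$. It also gives (\ref{eqmax}) if $\rho_{i,l}(Q)>J_l$, which
holds for small $\theta$ under the second assumption. The claim is
proved.

Suppose now that, for every large $n$, some $\F_i$ is not clean at
$x_n$. Replacing $I$ by a subset, we take $I$ minimal with this
property. Put $\varphi_n=\max_i\varphi_{i,n}$ and
$\lambda_n=\max_i\lambda_{i,n}$. If $\F_i$ is not clean at $x_n$, then
$\varphi_{i,n}(w_{n,\theta})$ is strictly decreasing near $\theta=0$.
So (\ref{eqmax}) shows that
\begin{equation}
\varphi_n(w_n)>2J_n-A_n
\label{eqfl}
\end{equation}
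for all large $n$. By (\ref{eqmax}) again,
$\deg_l\varphi_l=\deg_l\lambda_n$ for $l=n,n+1$. By Lemma
\ref{lmdeg}.1, $\deg_{n+1}\varphi_{n+1}$ is finite and at most
$(\deg_n\varphi_n)/q_n$. Hence $\deg_n\varphi_n\to0$.

The number $\deg_n\varphi_n$ is the minimum of $\deg_n\rho_{i,n}$ over
those $i$ with $\varphi_{i,n}(w_n)=\varphi_n(w_n)$. By Lemma
\ref{lmdeg}.2, there are a large $n$ and an index $i$ such that
\begin{equation}
\varphi_{i,n}(w_n)=\varphi_n(w_n),\qquad\deg_n\varphi_{i,n}=0.
\label{eqtop}
\end{equation}
By (\ref{eqmax}) and (\ref{eqfl}), we then have
$\deg_n\lambda_{i,n}=0$. Lemma \ref{lmdeg}.1 gives
$\deg_{n+1}\lambda_{i,n}=0$ and
$$
\lambda_{i,n}(w_{n+1})=\lambda_{i,n}(w_n)=\lambda_n(w_n)
\geqq\lambda_n(w_{n+1}).
$$
Using (\ref{eqmax}) and (\ref{eqfl}) at $n+1$, we see that
(\ref{eqtop}) holds for $n+1$ and the same $i$. By induction, $\F_i$
is clean at all later points. This contradicts the minimality of $I$.
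\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmres}}]
By Propositions \ref{prcross} and \ref{prinf}, we may assume that the
sequence has infinitely many smooth points and that $A<\infty$. If $p$
divides only finitely many $q_n$, we drop the first terms and apply
Proposition \ref{prlin} to all the summands. Otherwise, let $I$ be the
set of $i$ with $\lim_ns_{i,n}>0$. Dropping the first terms replaces
$A$ by a tail of its series and rescales all valuations by one factor.
So we may assume $s_{i,n}>A$ for all $i\in I$ and all $n$. The
summands indexed by $I$ are simultaneously clean for infinitely many
$n$, by Proposition \ref{prlin}. The others are clean for all large
$n$, by Proposition \ref{przero}.
\end{proof}

\section{The characteristic cycle and the Euler number}

We recall the results of \cite{S14} that we use; see also \cite{S17}.
Let $L_{i,a}\subset T^*X$ be the cycle defined by the line spanned by
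$\eta_{i,a}$. It is the direct image of a line bundle on a finite
covering of $D_i$, divided by the degree of the covering. Then
\begin{equation}
\Char j_!\F=\rank\F\cdot[T^*_XX]+\sum_{i,a}r_{i,a}L_{i,a}
+\sum_xm_x[T^*_xX].
\label{eqCC}
\end{equation}
The number $m_x$ is additive in $\F$ and \'etale local. If $\F$ is
tame at $x$, it is $\rank\F$ at a crossing point and $0$ at a smooth
point of $D$ \cite[Proposition 3.19]{S14}. If $f$ is a general linear
combination of the coordinates at $x\in D$, the Milnor formula
\cite[Theorem 3.16]{S14} reads
\begin{equation}
m_x=\dimtot\Phi,\qquad\Phi=R^1\psi_x(j_!\F,f).
\label{eqMil}
\end{equation}
The total dimension is the sum of the non-logarithmic slopes of
$\Phi$, the tame part having slope $1$. If $X$ is projective, the
intersection number of (\ref{eqCC}) with the zero section is
$\chi_c(U,\F)$ \cite[Theorem 3.18]{S14}.

\subsection{Slopes of vanishing cycles at a clean point}

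In this subsection and the next, until Theorem \ref{thmcl}, $\F$ is an
indecomposable clean sheaf on $U_x$ with $R\neq0$. Put
$(\kappa_1,\kappa_2)=(s_1,0)$ if $D$ is smooth at $x$, and
$(\kappa_1,\kappa_2)=(s_1,s_2+1)$ if $x$ is a crossing point. For a
test point $Q$ at $x$, put
$$
\kappa(Q)=\kappa_1v(t)+\kappa_2v(u),\qquad
\Delta(Q,\beta)=\{t=t(Q),\ v(u-u(Q))\geqq\beta\}.
$$

\begin{lm}\label{lmflow}
We can choose the coordinates so that, for every test point $Q$ at
$x$, the sheaf $\F$ is constant on $\Delta(Q,\beta)$ for
$\beta>\kappa(Q)$ and has no non-zero section on
$\Delta(Q,\kappa(Q))$. At a crossing point, we then have $s_2>0$,
$r_{2,a}=s_2+1$ and $\ord_x\eta_{2,a}=-s_1$.
\end{lm}

\begin{proof}
The disc $\Delta(Q,\kappa(Q))$ is the $T_2$-axis of $B_X(Q,R(Q))$.
Apply Proposition \ref{prfam}.2 to each axis. It shows that the
coefficients of $T_i$ in the linear forms (\ref{eqE}) are either all
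zero or all non-zero. We need them to be non-zero for $i=2$. At a
crossing point, this holds after exchanging the branches if necessary.
At a smooth point, it holds after replacing $t$ by $t(1+u)$ if
necessary.

Let $x$ be a crossing point. If $s_2=0$, the restriction of $\F$ to a
curve $t={\rm const}$ is tame at $u=0$. Then $\F$ is constant on
$\Delta(Q,\kappa(Q))$ for $Q$ close to that point, a contradiction.
The last two equalities follow from Lemma \ref{lmrel}.2.
\end{proof}

Let $f=u+\lambda t$ with $\lambda\in k^\times$ general, and normalize
$v(f)=1$. The Milnor fiber ${\mathbf D}$ of $f$ is the open unit disc
with coordinate $t$ over the completed algebraic closure of $k((f))$.
The branch $D_i$ meets it in one point $P_i$. For rational
$\theta\geqq0$, the cohomology of the disc $\{v(t_i)>\theta\}$ with
coefficients in $j_!\F$ is a stalk of nearby cycles on a blow-up of
$X$ \cite{Ber}. It is concentrated in degree $1$. Let $n_i(\theta)$ be
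its dimension, so that $n_i(0)=\dim\Phi$.

Let $Q$ be a point inducing the Gauss point of
$\{v(t_i)\geqq\theta\}$, and let ${\mathbf D}(Q,\rho)\subset{\mathbf D}$
be the disc $v(t-t(Q))\geqq\rho$. Put
$$
h_i(\theta)=\int_0^\infty
\bigl(\rank\F-\dim\Gamma({\mathbf D}(Q,\rho),j_!\F)\bigr)\,d\rho,
$$
$$
d_i=\sum_ar_{i,a},\qquad o_i=\sum_a\ord_x\eta_{i,a}.
$$
The monodromy groups of the discs ${\mathbf D}(Q,\rho)$ for
$\rho>\theta$ are the upper ramification groups at the Gauss point
\cite[Section 4]{Te}. So $h_i(\theta)-\theta\rank\F$ is the Swan
conductor at this point. It is continuous and piecewise linear in
$\theta$ \cite{Te}. Its right derivative is the Swan conductor at the
boundary of $\{v(t_i)>\theta\}$; see \cite[Proposition 4.1.8]{Ra} and
\cite[Theorem 1.9]{Bah}. Since $\lambda$ is general, the total
dimension of $\F$ at $P_i$ is $d_i$. Thus the formula of Deligne and
Kato \cite[Theorem 6.7]{K87} reads
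\begin{equation}
n_i(\theta)=\sum_{l:\ v(t_i(P_l))>\theta}d_l\ -\ h_i'(\theta+).
\label{eqDK}
\end{equation}

\begin{lm}\label{lmh}
{\rm 1.} For large $\theta$, we have $h_i(\theta)=d_i\theta-o_i$ and
$n_i(\theta)=0$.

{\rm 2.} On the interval $(\kappa_1+\kappa_2)\theta<1$, the function
$h_i(\theta)$ is proportional to $\theta$ and $n_i(\theta)=\dim\Phi$.
\end{lm}

\begin{proof}
By (\ref{eqDK}), it suffices to prove the assertions on $h_i$.

1. The slope decomposition along $D_i$ is defined near $P_i$, so we
may assume that there is a single slope $r$. If $r=1$, then
$h_i(\theta)=\theta\rank\F$ for large $\theta$. Let $r>1$. Let
$\partial=d/dt_i$ along the fiber, and let $c_a$ be the value at $P_i$
of $\langle t_i^r\eta_{i,a},\partial\rangle$. Since $\lambda$ is
general, $\sum_av(c_a)=o_i$.

We restrict (A) to the generic fiber of $f$. It gives a finite
covering $(S,P'_i)$ of a neighborhood of $P_i$, and an \'etale
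neighborhood of $\{P'_i\}\times\A^1$ in $S\times\A^1$. On the latter,
the pull-back of $\F$ by $t_i\mapsto t_i+t_i^rT$ is
$\bigoplus_a\cL(c_aT)$. An \'etale neighborhood has a section over an
analytic neighborhood of any given closed disc of
$\{P'_i\}\times\A^1$. So, for large $\theta$, the $a$-th summand
contributes $r\theta-v(c_a)$ to $h_i(\theta)$.

2. For $\rho>\theta$, we have $\kappa=(\kappa_1+\kappa_2)\theta<1$ on
${\mathbf D}(Q,\rho)$. So $\F$ is constant on $\Delta(Q_1,1)$ for
every point $Q_1$ of this disc. By Lemma \ref{lmT}.2, $\F$ has the
same sections on ${\mathbf D}(Q,\rho)$ and on its translate by
$u\mapsto u-f$, which lies in the curve $f=0$. By (A) on that curve,
$h_i(\theta)=\theta\cdot\dimtot_x(\F|_{f=0})$.
\end{proof}

Let $X'$ be obtained from $X$ by blowing up $x$, and then crossing
points of the inverse image $D'$ of $D\cup\{f=0\}$. Let $Z\subset X'$
be the fiber of $x$. Let $R\psi$ be the complex of nearby cycles of
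$j_!\F$ on $X'$.

\begin{lm}\label{lmsl}
Let $z\in Z$ be a closed point not on the proper transform of $D$.
Every slope of $R^q\psi_z$ equals $\max(1,\kappa(Q))$ for some test
point $Q$ at $z$ with $v(f)=1$.
\end{lm}

\begin{proof}
Let $\sigma\geqq1$ be a rational number not of this form. The values
of $\kappa$ at the test points form an interval. So either
$\kappa>\sigma$ at all of them, or $\sigma>1$ and $\kappa<\sigma$ at
all of them. Let $\G$ be a sheaf of pure slope $\sigma$ on the
punctured henselization of the $f$-line. Put $\F'=\F\otimes f^*\G$ on
the complement $U_z$ of $D'$ in the henselization at $z$.

Put $\beta=\max(\kappa,\sigma)$. It is the valuation of
$\varpi=t^{\kappa_1}u^{\kappa_2}$ in the first case and of
$\varpi=f^\sigma$ in the second. We have $\beta>v(f)$, and also
$\beta>v(u)$ if $x$ is a crossing point. The coordinates at $z$ are,
up to additive constants, monomials in $t$ and $f$, and also in $u$ if
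$x$ is a crossing point. Hence $u\mapsto u+\varpi T$ is a family of
discs at $z$, in the sense of Proposition \ref{prfam}. Its members are
the $\Delta(Q,\beta)$. On such a disc, one of $\F$ and $f^*\G$ is
constant. By Lemma \ref{lmflow} and (A), the other is constant on the
open disc and has no non-zero section on the closed disc. So $\F'$ has
the last two properties. In particular, $H^0(U_z,\F')=0$.

Let $0\to\F'\to\F''\to\Lambda\to0$ be an extension on $U_z$. A disc
has no non-trivial cyclic \'etale covering of degree $\ell$, so $\F''$
is constant on the open discs. Apply Proposition \ref{prfam}.2 to
$\F''$. The invariants of the $p$-group $H$ form a direct summand,
which maps isomorphically onto $\Lambda$. So $H^1(U_z,\F')=0$.

The inertia group of the $f$-line has $\ell$-cohomological dimension
$1$, and $R^q\psi=0$ for $q>1$. By the Hochschild--Serre spectral
sequence, $R^q\psi_z\otimes\G$ has no non-zero invariants. We conclude
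by taking for $\G$ the dual of the part of slope $\sigma$ of
$R^q\psi_z$.
\end{proof}

\begin{pr}\label{prsl}
Let $\beta>0$ be a rational number different from $1$ and from
$\kappa_1+\kappa_2$. The part $\Phi^{>\beta}$ of $\Phi$ of slopes
$>\beta$ has dimension
$$
\dim\Phi^{>\beta}=
\dim H^1(\{Q\in{\mathbf D}\mid\kappa(Q)>\beta\},\,j_!\F).
$$
\end{pr}

\begin{proof}
If $D$ is smooth at $x$ or if $\beta<\kappa_1+\kappa_2$, the domain
$\{\kappa>\beta\}$ is the disc
$\{(\kappa_1+\kappa_2)v(t)>\beta\}$. Otherwise it is the disjoint
union
\begin{equation}
\{\kappa_1v(t)>\beta-\kappa_2\}\amalg\{\kappa_2v(u)>\beta-\kappa_1\}.
\label{eqdom}
\end{equation}
For $\beta<1$, the assertion is thus Lemma \ref{lmh}.2.

Let $\beta>1$. Choose $X'$ so that $\{\kappa>\beta\}$ is the tube of a
closed subset $Z_1\subset Z$. By Lemma \ref{lmh}.1, we may also assume
that $R\psi$ vanishes at the points of $Z$ on the proper transform of
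$D$. By proper base change, we have a distinguished triangle
$$
R\Gamma_c(Z\setminus Z_1,R\psi)\to\Phi[-1]\to R\Gamma(Z_1,R\psi)\to,
$$
whose third term is the cohomology of $\{\kappa>\beta\}$. By Lemma
\ref{lmsl}, the first term has slopes $\leqq\beta$ and the third has
slopes $>\beta$.
\end{proof}

\subsection{The coefficients of the fibers}

Let $\F$ now be any sheaf that is clean at a crossing point
$x\in D_1\cap D_2$. We match the indices $a$ on the two branches by a
bijection compatible with a decomposition into indecomposable sheaves
on $U_x$. On each summand, $s_{1,a}$ and $s_{2,a}$ do not depend on
$a$. By Lemma \ref{lmflow}, on one of the two branches we have
$r_{i,a}=s_{i,a}+1$ for all $a$. So the sums below do not depend on
the bijection.

\begin{thm}\label{thmcl}
Assume that $\F$ is clean at $x$. If $x$ lies on a single component
$D_1$, then
$$m_x=\sum_as_{1,a}\ord_x\eta_{1,a}.$$
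If $x\in D_1\cap D_2$, then
$$
m_x=\sum_a\bigl(s_{1,a}\ord_x\eta_{1,a}+s_{2,a}\ord_x\eta_{2,a}
+r_{1,a}r_{2,a}+s_{1,a}s_{2,a}\bigr).
$$
\end{thm}

\begin{proof}
We may assume that $\F$ is indecomposable on $U_x$. The tame case was
recalled above, so let $R\neq0$. At a crossing point, we have
$n_1(\theta)=n_2(\theta)$ for $\theta<1$. By (\ref{eqMil}),
Proposition \ref{prsl} and (\ref{eqdom}), we get
$$
m_x=\int_0^\infty\dim\Phi^{>\beta}\,d\beta
=\sum_i\kappa_i\int_0^\infty n_i(\theta)\,d\theta.
$$
We integrate (\ref{eqDK}), using Lemma \ref{lmh} at both ends.

At a smooth point, the integral of $n_1$ is $o_1$, and $m_x=s_1o_1$.

At a crossing point, we have $v(t(P_2))=v(u(P_1))=1$. So the integrals
of $n_1$ and $n_2$ are $o_1+d_2$ and $o_2+d_1$. By Lemma \ref{lmflow},
$d_2=(s_2+1)\rank\F$ and $o_2=-s_1\rank\F$. Hence
$$
m_x=s_1(o_1+d_2)+(s_2+1)(o_2+d_1)=s_1o_1+(s_2+1)d_1.
$$
This is the stated formula, since $s_2o_2+s_1s_2\rank\F=0$ and
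$\sum_ar_{1,a}r_{2,a}=(s_2+1)d_1$.
\end{proof}

\begin{thm}\label{thmmain}
Let $X$ be a smooth surface over $k$. Let $\F$ be a sheaf on an
arbitrary dense open subscheme $U$, and let $x\in X\setminus U$ be a
closed point.

{\rm 1.} There is a composition $X'\to X$ of finitely many blow-ups at
closed points above $x$ such that, along the fiber $Z$ of $x$, the
boundary is a divisor with simple normal crossings and $\F$ is clean.

{\rm 2.} Let $X'$ be such a model, obtained by $n$ blow-ups, and let
$D_i$ be the components of its boundary. Let $f$ be a general linear
combination of coordinates at $x$. Then the coefficient of $[T^*_xX]$
in $\Char j_!\F$ is
\begin{align*}
m_x=\ &n\cdot\rank\F+\sum_{y\in Z}m_y\\
&+\sum_{D_i\subset Z}\sum_ar_{i,a}
\Bigl((K_{X'}+r_{i,a}D_i,\,D_i)-\sum_{y\in D_i}\ord_y\eta_{i,a}\Bigr)\\
&+\sum_{D_i\not\subset Z}\ \sum_{y\in D_i\cap Z}\ \sum_ar_{i,a}
\bigl(\ord_y(\eta_{i,a}\wedge df)-\ord_y\eta_{i,a}\bigr),
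\end{align*}
where the $m_y$ are given by Theorem {\rm\ref{thmcl}}.
\end{thm}

\begin{proof}
Assertion 1 follows from embedded resolution of curves and Theorem
\ref{thmres}.

By \cite[Theorem 3.16, Proposition 3.20]{S14}, the number $m_x$ is the
intersection number, supported above $Z$, of the section $df$ with the
characteristic cycle on $X'$. We compute it term by term in
(\ref{eqCC}). The zero section contributes $n$, since each blow-up
increases $c_2$ by $1$. A fiber $T^*_yX'$ contributes $1$. The
intersection with $L_{i,a}$ is the degree of the zero locus of $df$ in
the quotient line bundle $T^*X'/L_{i,a}$. For $D_i\not\subset Z$, this
gives the last line. For $D_i\subset Z$, it is
$(K_{X'},D_i)-\deg L_{i,a}$. Since $\eta_{i,a}$ is a rational section
of $L_{i,a}(r_{i,a}D_i)$, we have
\begin{equation}
\deg L_{i,a}=\sum_{y\in D_i}\ord_y\eta_{i,a}-r_{i,a}(D_i,D_i).
\label{eqL}
\end{equation}
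This gives the second line.
\end{proof}

\subsection{The Euler number}

\begin{thm}\label{thmEu}
Let $\F$ be a sheaf on a smooth connected separated surface $U$ over
$k$. There is a smooth projective compactification $X$, with boundary
$D=\bigcup D_i$ having simple normal crossings, on which $\F$ is clean
at every point. For every such $X$, we have
$$
\chi_c(U,\F)=\rank\F\cdot\chi_c(U)
+\sum_{i,a}s_{i,a}\,(K_X+D+s_{i,a}D_i,\,D_i)
+2\sum_x\sum_as_{1,a}s_{2,a}.
$$
Here $x$ runs through the crossing points of $D$, and $1,2$ denote the
two branches at $x$.
\end{thm}

\begin{proof}
The existence follows from resolution of singularities and Theorem
\ref{thmres}.

Put $O_{i,a}=\sum_{x\in D_i}\ord_x\eta_{i,a}$ and
$\gamma_{i,a}=s_{i,a}+1-r_{i,a}\geqq0$. We omit the indices $i,a$
where they are clear. The index formula, (\ref{eqL}) and Theorem
\ref{thmcl} give
\begin{align*}
\chi_c(U,\F)=\ &\rank\F\cdot c_2(X)
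+\sum_{i,a}\bigl(r\,(K_X+rD_i,D_i)-(r-s)\,O\bigr)\\
&+\sum_x\sum_a(r_1r_2+s_1s_2).
\end{align*}
If $r>s$, then $L_{i,a}$ is the conormal bundle by Lemma
\ref{lmrel}.1, so $O=(r-1)(D_i,D_i)$ by (\ref{eqL}). In all cases, the
term indexed by $(i,a)$ therefore equals
$$
(s+1)(K_X+D_i,D_i)+s^2(D_i,D_i)-\gamma\,(K_X+(s+1)D_i,\,D_i).
$$
If $\gamma>0$, then $\omega_{i,a}$ is a rational section of
$\Omega^1_{D_i}(\log)(sD_i)$ by Lemma \ref{lmrel}.2. Hence
$$(K_X+D+sD_i,\,D_i)=\sum_{x\in D_i}\ord_x\omega_{i,a}.$$
By cleanliness, the order of $\omega_{i,a}$ is $0$ at a smooth point
of $D$. At a crossing point, it is minus the slope along the other
branch. Summing over $i$ and $a$, we obtain
$$
-\sum_{i,a}\gamma\,(K_X+(s+1)D_i,\,D_i)
=\sum_x\sum_a\bigl(\gamma_1(1+s_2)+\gamma_2(1+s_1)\bigr).
$$
At a crossing point, $\gamma_1\gamma_2=0$ by Lemma \ref{lmflow}. So
$$r_1r_2+\gamma_1(1+s_2)+\gamma_2(1+s_1)=(1+s_1)(1+s_2).$$
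The non-logarithmic slopes have now disappeared, and we have
\begin{align*}
\chi_c(U,\F)=\ &\rank\F\cdot c_2(X)
+\sum_{i,a}\bigl((s+1)(K_X+D_i,D_i)+s^2(D_i,D_i)\bigr)\\
&+\sum_x\sum_a(1+s_1+s_2+2s_1s_2).
\end{align*}
Finally, $\chi_c(U)$ is the sum of $c_2(X)$, of
$\sum_i(K_X+D_i,D_i)$ and of the number of crossing points, and
$(D-D_i,D_i)$ is the number of crossing points on $D_i$. The formula
follows.
\end{proof}

\end{document}
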